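# The Guth–Katz theorem in every dimension, over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp point–line incidence bound in $F^d$, for every dimension $d$ and every field $F$, with a size restriction in positive characteristic. The bound has no $\varepsilon$ or logarithmic loss, and depends only on how many lines lie in varieties of bounded degree. For $d\ge4$ it is new even over the reals. We also prove Guth's conjecture on two-rich points of curves in all dimensions, and Zhang's Furstenberg set conjecture in $\mathbb F_p^d$.

## 1. Introduction

Kaplan, Sharir and Shustin [KSS], and independently Quilodrán [Q], proved that $n$ lines in $\mathbb R^d$ have $O(n^{d/(d-1)})$ joints. The paper [KSS] leaves two problems open: to count incidences, and to handle points whose lines do not span the whole space. Guth and Katz [GK] solved both in $\mathbb R^3$. We treat all dimensions and all fields.

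Throughout, $d\ge2$ and $F$ is algebraically closed. Statements over other fields follow by passing to the algebraic closure. We write $p$ for the characteristic, with $p=\infty$ in characteristic zero. A *variety* is a closed subset of $F^d$ of pure dimension, possibly reducible. Implied constants depend only on $d$, and on $E$ or $\varepsilon$ where these occur.

### Results

**Theorem 1 (structure).** There is $C=C(d)$ with the following property. Let $P$ be a set of $m$ points and $L$ a set of $n\ge1$ lines in $F^d$. Let $s\ge C$ be an integer and $r\ge C$ a real number, with $rs\le p$. Suppose that every line of $L$ contains at least $s$ points of $P$, and that $ns\ge rm$. Then for some $2\le j\le d$, a $j$-dimensional variety of degree at most $C$ contains at least $r^2s^{j-1}/C$ lines of $L$ and at least $rs^j/C$ points of $P$.

For a family of $n$ lines or curves, let $q_j$ be the largest number of its members in a $j$-dimensional variety of degree at most $\Delta$. Thus $q_d=n$. A point is *$r$-rich* if it lies on at least $r$ members.

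**Theorem 2 (incidences).** There are $\Delta,c>0$, depending only on $d$, such that the following holds. Let $L$ be a set of $n$ lines in $F^d$ with $q_2\le cp$ and $n\le cp^2$. The number of incidences with any set $P$ of $m$ points satisfies
$$I(P,L)\lesssim m+n+\sum_{j=2}^d m^{\frac2{j+1}}\,n^{\frac{j-1}{j+1}}\,q_j^{\frac1{j+1}}.\tag{1}$$
For every $r\ge2$, the number of $r$-rich points is
$$\lesssim \frac nr+\sum_{j=2}^d\frac{n\,q_j^{1/(j-1)}}{r^{(j+1)/(j-1)}}.\tag{2}$$

**Theorem 3 (curves).** There are $\Delta,C$, depending only on $d$ and $E$, such that the following holds. Let $\Gamma$ be a set of $n$ irreducible curves of degree at most $E$ in $F^d$, and put $Q=\max_{2\le j\le d}q_j^{1/(j-1)}$. If $CQ\le p$, the curves can be ordered so that each meets the union of the later ones in at most $CQ$ points. In particular, there are at most $CQn$ two-rich points.

So if $n\le(p/C)^{d-1}$, either there are $O(n^{d/(d-1)})$ two-rich points, or a bounded-degree variety of some dimension $2\le j<d$ contains $n^{(j-1)/(d-1)}$ of the curves. This is the dichotomy conjectured by Guth [G, Conjecture 2.5].

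**Theorem 4 (Furstenberg sets).** Let $p$ be prime and $2\le s\le p$. If $P\subset\mathbb F_p^d$ contains at least $s$ points of some line in every direction, then
$$|P|\gtrsim p^{\frac{d-1}2}s^{\frac{d+1}2}.$$

Zhang constructed sets attaining these exponents and conjectured that they are optimal; see [Z, Theorem 2.8] and [EE].

Theorem 1 also bounds rich lines. In characteristic zero, suppose that at most $m_j$ of $m$ given points lie on any $j$-dimensional variety of degree at most $C$. Then for $s\ge2$, only $O(m/s+\sum_{j=2}^d mm_j/s^{j+1})$ lines contain $s$ of the points. This is the bounded-degree form of a conjecture of Dvir and Gopi [DG, Conjecture A.2].

**Sharpness.** Work in a $j$-flat in characteristic zero, and write $[k]=\{1,\dots,k\}$. Take $P=[s]\times[2sk]^{j-1}$ and the lines $t\mapsto(t,a+tb)$ with $a\in[sk]^{j-1}$ and $b\in[k]^{j-1}$. Then $r=ns/m\asymp k^{j-1}$, $n\asymp r^2s^{j-1}$ and $m\asymp rs^j$. Slicing at $t=0$ and at infinity shows that $q_i\lesssim(sk^2)^{i-1}$ for $i<j$. Thus Theorem 1 is sharp for every $j$, and no term of the sum in (1) can be dropped.

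### Previous results

* **$d=2$.** Here (1) is the Szemerédi–Trotter theorem. It was recently proved over all fields by Lewko [L], and independently over prime fields by Miao and Xie [MX]. This gives Theorem 4 for $d=2$. Gan's higher-dimensional reduction [Ga] concerns families of flats with no condition on their directions.
* **$d=3$.** Guth and Katz [GK] proved (2) over $\mathbb R$. Kollár [Ko] and Guth and Zahl [GZ1] treated two-rich points over general fields. Pham, Shen, Tran and Xue [PSTX] recently treated $r$-rich points over general fields, with plane term $nq_2/r^2$ in place of the sharp $nq_2/r^3$.
* **$d=4$, over $\mathbb R$.** Sharir and Solomon [SS] proved (1) with an extra factor $2^{O(\sqrt{\log m})}$. Guth and Zahl [GZ2] proved Guth's conjecture with an $n^\varepsilon$ loss.
* **General $d$.** Sharir, Sheffer and Solomon [SSS] proved bounds over $\mathbb R$ with $\varepsilon$ losses and extra conditions on the $q_j$. Walsh [W] proved the analogue of (1) over $\mathbb R$, and of the two-rich bound over every field, with $q_j$ replaced by $\max_V\#\{\ell\subset V\}/\deg V$. That maximum runs over $j$-dimensional varieties of *all* degrees, as do the concentration parameters in [TYZa]. Over general fields, Walsh's exponent of $r$ in (2) is the weaker $j/(j-1)$.

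Two things are therefore new in general dimension: the sharp dependence on $r$ over arbitrary fields, including $\mathbb C$, and the fact that only varieties of bounded degree matter.

Our constant $\Delta$ comes from a compactness argument and is not explicit, whereas the results above for lines in dimensions three and four test only flats and quadrics. We do not claim that the range $n\le cp^2$ is optimal for $d\ge4$.

### Method

The theorems follow from two independent propositions.

**Proposition A.** Let $0<\varepsilon\le1$, let $r>0$, and let $s\ge8$ be an integer. Suppose that each line of a set $L$ of $n\ge1$ lines in $F^d$ contains at least $s$ points of an $m$-point set $P$, and that $ns\ge rm$. Assume one of the following:

* (i) $r\ge1$ and $rs\le p$;
* (ii) the lines have distinct directions $(1,b)$ with $b\in J^{d-1}$, where $J\subset F$ is finite and $|J|\le p/(1000d^2)$.

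Then either $n\gtrsim r^2s^{d-1}$, or a nonzero polynomial of degree at most $\varepsilon s$ vanishes on at least $n/2$ of the lines.

**Proposition B.** There is $C_B=C_B(d,E)\ge1$ with the following property. Let $\Gamma$ be a nonempty finite set of irreducible curves of degree at most $E$, contained in a hypersurface of degree at most $D$ in $F^d$, where $C_BD<p$. Then there is a nonempty $\Gamma'\subset\Gamma$, contained in a hypersurface of degree at most $C_B$, such that each curve of $\Gamma'$ meets the union of $\Gamma\setminus\Gamma'$ in at most $C_BD$ points.

Proposition A uses Lewko's polynomials in a point and a direction, and his degree estimate (3) below. We combine them with the handicaps introduced for joints in [YZ, TYZh]. The main difficulty is that the directions at a point may cluster on varieties of many dimensions and degrees. Lemmas 5 and 6 handle all such clustering at once. A Wronskian is also used in [PSTX].

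Proposition B is motivated by the boundedness of varieties connected by chains of low-degree curves [KMM]. Its proof borrows the idea of nilpotent approximation from sub-Riemannian geometry.

Besides textbook algebra, we use one outside result.

**Containment theorem** [ELS, HH]. If $I$ is a radical ideal in a polynomial ring over a field, and its minimal primes have height $e$, then the symbolic power $I^{(ek)}$ is contained in $I^k$ for every $k\ge1$.

## 2. Proof of Proposition A

Put $e=d-1$. For a polynomial $g$ and a point $b$, the *Taylor form* $g_{b,j}(u)$ is the homogeneous part of degree $j$ of $g(b+u)$. The order $\operatorname{ord}_b g$ is the least $j$ with $g_{b,j}\ne0$.

The *Hasse derivative* of multi-index $\beta$ is the coefficient of $v^\beta$ in $g(\,\cdot+v)$. It lowers orders by at most $|\beta|$ and commutes with taking Taylor forms.

For a nonzero vector $v$, the *degree along $v$*, written $\deg_vG$, is the degree in $\lambda$ of $G(w+\lambda v)$, with $w$ indeterminate. We also use these notions for polynomials with coefficients in $F[t]$.

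### 2.1. The directions at one point

Fix a finite set $S\subset F^e$, integers $(\mu_b)_{b\in S}$, and an integer $N\ge|S|$. For $b\in S$ and $j\ge0$, call $g$ *$(b,j)$-admissible* if
$$\operatorname{ord}_{b'}g\ge j+\mu_{b'}-\mu_b\qquad\text{for all }b'\in S.$$
Call $b$ *live* if, for some $j$, there is a $(b,j)$-admissible $g$ with $\deg g\le2N$ and $g_{b,j}\ne0$.

**Lemma 5.** For each live $b$ there are a basis $u_{b,1},\dots,u_{b,e}$ of $F^e$ and numbers $\nu_{b,i}\in[1,6N]$ such that:

(a) if $g$ is $(b,j)$-admissible and $\deg g\le N+l$, where $l\ge0$, then $\deg_{u_{b,i}}g_{b,j}\le\nu_{b,i}(1+l/N)$;

(b) $\displaystyle\sum_{b\text{ live}}\ \prod_{i=1}^e\nu_{b,i}\le(12N)^e$.

*Proof.* Fix a live $b$. For $k\ge1$, let $B_b(k)_j$ be the space of forms $g_{b,j}$ for which
$$\deg g\le3Nk,\qquad \operatorname{ord}_{b'}g\ge j+k(\mu_{b'}-\mu_b)\quad(b'\in S).$$
Put $B_b(k)=\bigoplus_jB_b(k)_j$. This space is closed under Hasse derivatives, and $B_b(k)B_b(k')\subset B_b(k+k')$.

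Differentiating a polynomial that shows $b$ is live, we get a $(b,0)$-admissible $g_0$ with $\deg g_0\le2N$ and $g_0(b)=1$. Hence $1\in B_b(1)$, and the spaces $B_b(k)$ increase with $k$. Choose $\psi_b$ of degree less than $|S|$, equal to $1$ at $b$ and to $0$ on $S\setminus\{b\}$. Multiplying $g_0\psi_b$ by affine functions vanishing at $b$ shows that $B_b(1)$ contains all linear forms.

For $\lambda>0$, let $Z(\lambda)\subset F^e$ be the common zero set of all the spaces $B_b(k)_j$ with $j>\lambda k$. These closed cones increase with $\lambda$. They equal $\{0\}$ for $\lambda<1$ and $F^e$ for $\lambda\ge3N$. Define
$$\lambda_{b,i}=\inf\{\lambda:\dim Z(\lambda)\ge i\}\in[1,3N],\qquad \nu_{b,i}=2\lambda_{b,i}.$$
Since $\dim Z(\nu_{b,i})\ge i$, we can successively choose independent vectors $u_{b,i}\in Z(\nu_{b,i})$.

*Part (a).* Suppose that a form $G\in B_b(k)$ has degree $a$ along $u$. In coordinates where $u=(1,0,\dots,0)$, it contains a monomial of degree $a$ in the first variable. Differentiating away the other variables of this monomial gives a form in $B_b(k)_a$ that is nonzero at $u$. Thus $u\in Z(\lambda)$ implies $a\le\lambda k$.

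Given $g$ as in (a), take $k=\lfloor l/N\rfloor+1$. The polynomial $gg_0^{k-1}$ shows that $g_{b,j}\in B_b(k)$, and (a) follows.

*Part (b).* We first bound $\dim B_b(k)$ from below. Choose forms $G_e,\dots,G_1$, in this order, so that
$$G_i\in B_b(k_i)_{j_i},\qquad j_i/k_i>\lambda_{b,i}/2,$$
and so that $G_i,\dots,G_e$ define a cone of pure dimension $i-1$.

This is possible because $\dim Z(\lambda_{b,i}/2)<i$. For each component of the previous cone, some form with $j/k>\lambda_{b,i}/2$ does not vanish on it. Suitable powers of these forms have a common degree, and lie in a single space $B_b(k_i)_{j_i}$ with $j_i/k_i>\lambda_{b,i}/2$. Let $G_i$ be a generic linear combination of these powers.

The $G_i$ are a homogeneous system of parameters. So the polynomial ring is a free module of rank $\prod j_i$ over $F[G_1,\dots,G_e]$. A basis of this module lies in some $B_b(k_0)$. Multiplying it by the monomials $\prod G_i^{a_i}$ with $\sum a_ik_i\le k-k_0$ gives
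$$\dim B_b(k)\ge(1-o(1))\frac{k^e}{e!}\prod_i\frac{\nu_{b,i}}4\qquad(k\to\infty).$$

Next we bound the sum of these dimensions from above. For each live $b$ and each $j$, lift a basis of $B_b(k)_j$ to polynomials $g$ as in the definition, and multiply them by $\psi_b$. We claim that all the resulting polynomials are linearly independent.

In a nontrivial relation, take a pair $(b,j)$ that occurs and minimizes $j-k\mu_b$. A polynomial that occurs with a pair $(b',j')$, where $b'\ne b$, has order at least $j'+k(\mu_b-\mu_{b'})+1>j$ at $b$. One that occurs with $(b,j')$, where $j'\ne j$, also has order greater than $j$. Taking Taylor forms of degree $j$ at $b$ gives a nontrivial relation within a basis, which is impossible. Hence
$$\sum_{b\text{ live}}\dim B_b(k)\le\binom{3Nk+|S|+e}{e}.$$
Letting $k\to\infty$ proves (b). ∎

### 2.2. The points on one line

The next lemma turns degree bounds that hold to high order at many values of $t$ into degree bounds that hold identically in $t$.

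**Lemma 6.** Let $s,N,h$ be positive integers with $h\ge4e$, and let $\Theta$ be a real number with $0<\Theta\le p$. Let $A\subset F$ have at most $s$ elements, and choose a nonzero $v_\alpha\in F^{2e}$ for each $\alpha\in A$. There is $A'\subset A$ with $|A'|\le8e^2\Theta/h$ and the following property.

Let $G\in F[t][w_1,\dots,w_{2e}]$ satisfy $\deg_tG\le sN$. Suppose that, for every $\alpha\in A$ and $l\ge0$, the coefficient of $(t-\alpha)^l$ in $G$ has degree at most $(N+l)/h$ along $v_\alpha$. Then
$$\deg_{v_\alpha}G\le2sN/\Theta\qquad\text{for all }\alpha\in A\setminus A'.$$

*Proof.* Consider the $F[t]$-module of linear forms $\xi$ in $w$, with coefficients in $F[t]$, such that $(t-\alpha)^h$ divides $\xi(v_\alpha)$ for all $\alpha\in A$. It is free of rank $2e$. Choose a basis $\xi_1,\dots,\xi_{2e}$ minimizing the sum of the $t$-degrees $\delta_i$. The leading $t$-coefficients of the $\xi_i$ are independent linear forms, since a dependence would let us lower one degree.

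Write
$$\widetilde G:=G\prod_{\alpha\in A}(t-\alpha)^N=\sum_\gamma c_\gamma(t)\,\xi^\gamma,\qquad c_\gamma\in F(t).$$
We claim that the $c_\gamma$ are polynomials. At a point outside $A$, the localized module contains all linear forms, so no $c_\gamma$ has a pole there. At $\alpha\in A$, take coordinates with $v_\alpha=(1,0,\dots,0)$. The localized module has basis $(t-\alpha)^hw_1,w_2,\dots,w_{2e}$. By hypothesis, the coefficient of $w_1^a$ in $\widetilde G$ is divisible by $(t-\alpha)^{ha}$. So $\widetilde G$ is a polynomial in this basis over the local ring, and again there is no pole.

Since the leading coefficients of the $\xi_i$ are independent,
$$\deg_t\widetilde G=\max_\gamma\Big(\deg c_\gamma+\sum_i\gamma_i\delta_i\Big).$$
Thus $\sum_i\gamma_i\delta_i\le2sN$ whenever $c_\gamma\ne0$. Call $\xi_i$ *short* if $\delta_i<\Theta$. Each monomial $\xi^\gamma$ that occurs has at most $2sN/\Theta$ factors that are not short. So the conclusion holds at every $\alpha$ where all short forms satisfy $\xi_i(v_\alpha)=0$ in $F[t]$. Let $A'$ consist of the other $\alpha$.

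To bound $|A'|$, fix a short form $\xi$. The space $\{\xi(v):v\in F^{2e}\}$ has dimension at most $2e$, and has a basis of polynomials of distinct degrees below $\Theta\le p$. Their Wronskian is nonzero, because its top coefficient is a nonzero multiple of the Vandermonde determinant of the degrees. Its degree is at most $2e\Theta$.

If $\xi(v_\alpha)\ne0$, we can include this polynomial in a basis. The Wronskian therefore vanishes at $\alpha$ to order at least $h-2e\ge h/2$. This happens for at most $4e\Theta/h$ values of $\alpha$. Now sum over the at most $2e$ short forms. ∎

### 2.3. The counting argument

Choose coordinates $(t,y)\in F\times F^e$ so that every $\ell\in L$ has the form $y=a_\ell+tb_\ell$. In case (ii), keep the given coordinates. Let $K=1+\lceil e/\varepsilon\rceil$, let $N\ge n$ be a sufficiently divisible integer, and put $D=sN/8$.

Let $\mathcal V(D)$ be the space of polynomials in $(t,y,b)$ of degree at most $D$ in $(t,y)$ and at most $N$ in $b\in F^e$. Then
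$$\dim\mathcal V(D)\gtrsim s^dN^{2e+1}.$$
Substituting $y=a+tb$, we regard its elements as polynomials in $(a,b)$ over $F[t]$. They have $t$-degree at most $D$. Write $\operatorname{ord}_\ell f$ and $f_{\ell,j}$ for the order and Taylor forms at $(a_\ell,b_\ell)$.

Given integers $(\mu_\ell)_{\ell\in L}$, called *handicaps*, say that $f$ is *$(\ell,j)$-admissible* if
$$\operatorname{ord}_{\ell'}f\ge j+\mu_{\ell'}-\mu_\ell\qquad\text{for all }\ell'\in L.$$
Define
$$\mathcal G_\ell(D)=\bigoplus_{j\ge0}\{f_{\ell,j}:f\in\mathcal V(D)\text{ is }(\ell,j)\text{-admissible}\}.$$

**Step 1: the handicaps can be chosen so that $\dim\mathcal G_\ell(D)\ge\dim\mathcal V(D)/(2n)$ for every $\ell$.**

Let $c(\mu)$ be the codimension in $\mathcal V(D)$ of $\{f:\operatorname{ord}_\ell f\ge\mu_\ell\text{ for all }\ell\}$. For $\mu\in\mathbb Z_{\ge0}^L$, set
$$\Psi(\mu)=\sum_{i\ge0}c(\mu-i\mathbf 1)-\frac{\dim\mathcal V(D)}{2n}\sum_\ell\mu_\ell .$$
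The first sum has finitely many nonzero terms. A nonzero element of $\mathcal V(D)$ has all orders at most $D+N$, so
$$\Psi(\mu)\ge\dim\mathcal V(D)\left(\tfrac12\max_\ell\mu_\ell-D-N\right).$$
Thus $\Psi$ attains a minimum. Increasing $\mu_\ell$ by one increases the first sum by exactly $\dim\mathcal G_\ell(D)$, with the term $i$ contributing the summand $j=\mu_\ell-i$. So a minimizer has the required property.

Fix these handicaps. Put $\mathcal G_\ell=\mathcal G_\ell(2D)\supset\mathcal G_\ell(D)$, and define
$$M_\ell(v)=\max\{\deg_vG:0\ne G\in\mathcal G_\ell\}\qquad(0\ne v\in F^{2e}).$$
We look for one line for which $\mathcal G_\ell$ is small.

**Step 2: degenerate lines.**

Call $\ell$ *degenerate* if $\mathcal G_\ell$ contains a nonzero form of degree $j>KN$. If such lines exist, take one with least handicap. It supplies a nonzero $f\in\mathcal V(2D)$ with
$$f\in(y-a_{\ell'}-tb_{\ell'},\ b-b_{\ell'})^{KN}$$
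for every degenerate $\ell'$.

Write $f=\sum_\beta g_\beta(t,y)b^\beta$, and choose a nonzero $g_\beta$ with $|\beta|$ maximal. It is a Hasse derivative of $f$ in $b$, at fixed $(t,y)$, of order at most $N$. So it vanishes to order at least $(K-1)N$ along every degenerate line. Its degree is at most $sN$.

Let $I$ be the homogeneous ideal of the union of the degenerate lines in $\mathbb P^d$. By the containment theorem, the homogenization of $g_\beta$ lies in $I^{(K-1)N/e}$. Hence $I$ contains a nonzero form of degree at most $es/(K-1)\le\varepsilon s$.

If at least half the lines are degenerate, we have the second alternative of the proposition. Assume from now on that fewer than half are.

**Step 3: the constraint at a point.**

Let $x=(t_x,y_x)\in P$, and put $\tau=t-t_x$ and $z=a+t_xb-y_x$. Then $(z,b)$ are affine coordinates on the space of lines, and the lines through $x$ are those with $z=0$. Since $y=y_x+z+\tau b$, every $f\in\mathcal V(2D)$ has an expansion
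$$f=\sum_{l,\gamma}\tau^lz^\gamma f^{l,\gamma}(b),\qquad \deg f^{l,\gamma}\le N+l.\tag{3}$$

Apply Section 2.1 to $S=\{b_\ell:x\in\ell\in L\}$, with the handicaps $\mu_\ell$. Suppose $x\in\ell$ and $f$ is $(\ell,j)$-admissible. Then $f^{l,\gamma}$ is $(b_\ell,j-|\gamma|)$-admissible for $|\gamma|\le j$, and
$$f_{\ell,j}=\sum_{l}\sum_{|\gamma|\le j}\tau^lz^\gamma\,(f^{l,\gamma})_{b_\ell,\,j-|\gamma|}.$$

Call the incidence $(x,\ell)$ *live* if $b_\ell$ is live in $S$. If it is not live, this expansion shows that $\tau^N$ divides every element of $\mathcal G_\ell$. Since $\mathcal G_\ell\ne0$, each line has at most $2D/N=s/4$ incidences that are not live.

For a live incidence, Lemma 5(a) gives numbers $\nu_{x,\ell,i}\in[1,6N]$ and a basis $v_{x,\ell,1},\dots,v_{x,\ell,e}$ of
$$T_x=\{(-t_xu,u):u\in F^e\}\subset F^{2e},$$
such that, for all $G\in\mathcal G_\ell$ and $l\ge0$,
$$\deg_{v_{x,\ell,i}}\big(\text{coefficient of }(t-t_x)^l\text{ in }G\big)\le\nu_{x,\ell,i}(1+l/N).\tag{4}$$

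Call a live incidence *heavy* if $\prod_i\nu_{x,\ell,i}>40(12N)^e/r$. By Lemma 5(b), there are at most $mr/40\le ns/40$ heavy incidences. So at most $n/10$ lines have more than $s/4$ of them.

**Step 4: in case (ii), all but $n/10$ lines satisfy**
$$M_\ell(v)\ge\max(1,3sN/p)\qquad\text{for all }v\ne0.\tag{5}$$

Put $k_0=2e|J|$ and $\lambda=10dk_0\le p/50$. Consider the linear map
$$F[t,y]_{\le\lambda}\longrightarrow\bigoplus_{\ell\in L}\big(F[t]_{\le\lambda}\oplus F[t]_{<\lambda}^{\,e}\big),\qquad g\longmapsto(g|_\ell,\nabla_yg|_\ell)_\ell .$$
By Hermite interpolation, a polynomial $\phi$ of degree at most $k_0$ can have arbitrary values and gradients on $J^e$. For $k_0\le k\le\lambda$, the image of $g=t^k\phi(y/t)$ has top terms $\phi(b_\ell)t^k$ and $\nabla\phi(b_\ell)t^{k-1}$. Eliminating top terms successively shows that the cokernel has dimension at most $ndk_0$.

It follows that the gradients of those $g$ which vanish on every line form a subspace of codimension at most $ndk_0$ in $\bigoplus_\ell F[t]_{<\lambda}^{\,e}$. Each line on which these gradients fail to span $F(t)^e$ contributes at least $\lambda$ to the codimension. So there are at most $n/10$ such lines.

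Let $\ell$ be any other line, and let $v=(v',v'')\ne0$. Some $g$ of degree at most $\lambda$, vanishing on all the lines, has
$$g_{\ell,1}(v)=\nabla_yg|_\ell\cdot(v'+tv'')\ne0.$$
By Step 1 there is an $(\ell,j)$-admissible $f\in\mathcal V(D)$ with $f_{\ell,j}\ne0$. The product $fg^{D/\lambda}$ shows that $f_{\ell,j}\,g_{\ell,1}^{D/\lambda}\in\mathcal G_\ell$. Hence $M_\ell(v)\ge D/\lambda$, which gives (5).

**Step 5: one good line.**

By Steps 2–4, there is a nondegenerate line $\ell$ that has at most $s/4$ heavy incidences and, in case (ii), satisfies (5). Choose a set $X\subset P\cap\ell$ with $s/2\le|X|\le s$ whose incidences with $\ell$ are live and not heavy. We drop $\ell$ from the notation $v_{x,\ell,i}$ and $\nu_{x,\ell,i}$.

Choose a basis of $F^{2e}$ greedily, with each vector minimizing $M_\ell$ outside the span of the earlier ones. Let $M_1\le\dots\le M_{2e}\le KN$ be the resulting values. Counting monomials in this basis gives
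$$\dim\mathcal G_\ell\le(2D+1)\prod_{k=1}^{2e}(M_k+1).\tag{6}$$
The vectors with $M_\ell(v)<M_k$ span a space of dimension less than $k$.

Call $k$ *usable* if $M_k\ge\max(1,3sN/p)$, and put $C_1=200e^4K$. For each usable $k$ and each $i\le e$, apply Lemma 6 to the vectors $v_{x,i}$, with
$$h=\Big\lceil\frac{C_1N}{M_k}\Big\rceil,\qquad \Theta=\frac{3sN}{M_k},\qquad A=\Big\{t_x:x\in X,\ \nu_{x,i}\le\frac{M_k}{2C_1}\Big\}.$$
Here $\Theta\le p$ and $4e\le h\le2C_1N/M_k$. So (4) verifies the hypothesis of the lemma for every $G\in\mathcal G_\ell$. Outside at most $24e^2s/C_1$ points $x\in X$, we obtain
$$\nu_{x,i}\le M_k/(2C_1)\ \Longrightarrow\ M_\ell(v_{x,i})\le\tfrac23M_k<M_k.\tag{7}$$

There are at most $2e^2$ applications, and together they exclude at most $s/4$ points. At least two points $x,x'\in X$ remain. Since $t_x\ne t_{x'}$, we have $T_x\oplus T_{x'}=F^{2e}$. So the $2e$ vectors $v_{x,i},v_{x',i}$ are independent.

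Sort their numbers $\nu$ as $\nu_{(1)}\le\dots\le\nu_{(2e)}$. For usable $k$, we must have $\nu_{(k)}>M_k/(2C_1)$. Otherwise (7) would give $k$ independent vectors with $M_\ell(v)<M_k$.

In case (ii) every $k$ is usable. The two incidences are not heavy, so
$$\prod_k(M_k+1)\lesssim N^{2e}/r^2.\tag{8}$$
In case (i), an unusable $k$ has $M_k\le3sN/p\le3N/r$. Thus $M_k+1\lesssim\max(\nu_{(k)},N/r)$ for every $k$. Moreover,
$$\prod_{i=1}^e\max(\nu_{x,i},N/r)\le\max\Big(\prod_i\nu_{x,i},\ (6N)^{e-1}N/r\Big)\lesssim N^e/r,$$
and likewise for $x'$. So (8) holds in this case too.

Step 1, (6) and (8) now give
$$\frac{s^dN^{2e+1}}n\lesssim\dim\mathcal G_\ell\lesssim\frac{sN^{2e+1}}{r^2}.$$
Hence $n\gtrsim r^2s^{d-1}$. ∎

## 3. Proof of Proposition B

We construct a polynomial of bounded degree whose coefficients are rational functions of degree $O(D)$ that are constant along the curves. The following lemma supplies the necessary dimension count.

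**Lemma 7.** Let $\mathfrak n$ be a nilpotent Lie algebra of finite dimension $h$ over a field of characteristic zero, generated by $Y_1,\dots,Y_c$. Let $M$ be a finite-dimensional $\mathfrak n$-module generated by a vector $\eta$, and suppose $Y_i^\kappa\eta=0$ for all $i$, where $\kappa\ge1$. Then $\dim M=O(\kappa^h)$, with a constant depending only on $\mathfrak n$ and the $Y_i$.

*Proof.* Let $Y\in\mathfrak n$, and let $U$ be a product of $l$ elements of $\mathfrak n$ in the enveloping algebra. Then $(\operatorname{ad}Y)^iU=0$ for $i>hl$. The identity $Y^aU=\sum_i\binom ai((\operatorname{ad}Y)^iU)Y^{a-i}$ gives
$$Y^b\eta=0\ \Longrightarrow\ Y^{b+hl}U\eta=0.\tag{9}$$
In particular, each $Y_i$ acts nilpotently on $M$.

Call $Y$ *tame* if there is an integer $A$ such that $Y^{A\kappa}\eta=0$ for every triple $(M,\eta,\kappa)$ as in the statement. The $Y_i$ are tame. Let $Y$ be tame, and let $X$ be a scalar multiple of $Y_i$. The vector $\exp(-X)\eta$ is a combination of the $Y_i^l\eta$ with $l<\kappa$. By (9),
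$$(\exp(\operatorname{ad}X)Y)^a\eta=\exp(X)\,Y^a\exp(-X)\eta=0\qquad\text{for }a=(A+h)\kappa.$$
So the span of the tame elements is stable under every such $\exp(\operatorname{ad}X)$, and hence under every $\operatorname{ad}Y_i$. It is therefore all of $\mathfrak n$.

Choose a tame basis $Z_1,\dots,Z_h$. By the Poincaré–Birkhoff–Witt theorem, the vectors $Z_1^{a_1}\cdots Z_h^{a_h}\eta$ span $M$. Applying (9) from right to left shows that such a vector vanishes unless every $a_i$ is $O(\kappa)$. ∎

Suppose Proposition B is false for some $d$ and $E$. For each integer $\iota\ge1$, choose a counterexample $(F_\iota,\Gamma_\iota,D_\iota)$ to the value $C_B=\iota$. Its characteristic satisfies $p_\iota>\iota D_\iota$. Fix a nonprincipal ultrafilter on the indices. "Almost all" refers to this ultrafilter.

**Step 1: a generic point.**

Let $R$ be the ring of sequences $f_\iota\in F_\iota[x_1,\dots,x_d]$ with $\sup_\iota\deg f_\iota/D_\iota<\infty$, modulo equality for almost all $\iota$. It is a $\mathbb Q$-algebra with commuting derivations $\partial_1,\dots,\partial_d$. Let $I\subset R$ be the radical ideal of sequences that vanish on all curves of $\Gamma_\iota$ for almost all $\iota$.

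Take a nonzero $f^0_\iota$ of least degree vanishing on $\Gamma_\iota$. Its degree is at most $D_\iota<p_\iota$, so some partial derivative is nonzero. By minimality, that derivative does not vanish on all of $\Gamma_\iota$. Thus $f^0\in I$ and $\partial_if^0\notin I$ for some $i$. Choose a minimal prime $\mathfrak p$ over $I$ with $\partial_if^0\notin\mathfrak p$. Since $R/I$ is reduced, its localization at $\mathfrak p$ is a field. Therefore
$$\text{for each }f\in\mathfrak p\text{ there is }W\notin\mathfrak p\text{ with }Wf\in I.\tag{10}$$

Let $\mathcal K$ be the fraction field of $R/\mathfrak p$, and let $\Omega$ be its algebraic closure. Both have characteristic zero. Bars denote images in $\mathcal K$.

Suppose $v\in\Omega^d$ satisfies $v\cdot\overline{\nabla f}=0$ for all $f\in\mathfrak p$. There is then a unique derivation $\theta_v$ of $\Omega$ with $\theta_v\bar f=v\cdot\overline{\nabla f}$ for all $f\in R$. These derivations form an $\Omega$-vector space $\mathfrak g$. It is closed under brackets, because the second derivatives cancel in a commutator. Since $\overline{\nabla f^0}\ne0$,
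$$\dim\mathfrak g\le d-1.\tag{11}$$

**Step 2: the curves through the generic point.**

Let $g=(g_1,\dots,g_{d-1})$ be polynomials of degree at most $E$ in $x$ with indeterminate coefficients. Write $R[g]$ for the polynomial ring over $R$ in these coefficients. Let $v_g$ be the vector of signed maximal minors of the Jacobian of $g$. Then $\delta=v_g\cdot\nabla$ is a derivation of $R[g]$ that kills the indeterminate coefficients and each $g_i(x)$.

Let $\mathfrak a\subset R[g]$ be the ideal generated by the $g_i(x)$ and by all $\delta^kf$ with $f\in\mathfrak p$ and $k\ge0$. It is stable under $\delta$. In a $\mathbb Q$-algebra, the radical of a $\delta$-stable ideal is $\delta$-stable. So $\delta$ acts on
$$\mathcal S=R_{\mathfrak p}[g]\big/\sqrt{\mathfrak aR_{\mathfrak p}[g]},$$
which is a reduced, finitely generated $\mathcal K$-algebra.

Let $\mathcal C$ be the set of $\Omega$-points of $\mathcal S$. Its elements are tuples $g$ with coefficients in $\Omega$. Let $H\subset\Omega^d$ be the span of the vectors $v_g(\bar x)$ for $g\in\mathcal C$. The generators $\delta f$ of $\mathfrak a$ ensure that $\theta_v$ is defined for every $v\in H$.

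The space $H$ is invariant under $\operatorname{Gal}(\Omega/\mathcal K)$, so it has a basis $h_1,\dots,h_c$ in $\mathcal K^d$. Put $X_i=\theta_{h_i}$. These derivations preserve $\mathcal K$. By the Nullstellensatz, the image of $v_g$ in $\mathcal S^d$ equals $\sum\phi_ih_i$ for some $\phi_i\in\mathcal S$. Hence, in $\mathcal S$,
$$\delta a=\sum_i\phi_i\,X_ia\qquad(a\in\mathcal K).\tag{12}$$

Let $\mathcal D_k$ be the left $\Omega$-span of the compositions of at most $k$ of the $X_i$, regarded as operators on $\Omega$. Put $\mathcal D_{-1}=0$ and $\mathcal D=\bigcup_k\mathcal D_k$. For $N\ge1$, let
$$\mathbf m=(\bar x^\alpha)_{|\alpha|\le N}\in\Omega^{\binom{N+d}d},\qquad \kappa=E^{d-1}N+1.$$
Operators act on vectors coordinatewise. We claim that
$$\theta_v^\kappa\,\mathbf m\in\mathcal D_{\kappa-1}\mathbf m\qquad\text{whenever }g\in\mathcal C\text{ and }v=v_g(\bar x)\ne0.\tag{13}$$

Let $\mathbf m_k$ be the value of $\delta^k\mathbf m$ at $g$. Iterate (12) using the Leibniz rule, and evaluate at $g$. Since $\theta_v=\sum\phi_i(g)X_i$, we get
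$$\mathbf m_k\in\theta_v^k\mathbf m+\mathcal D_{k-1}\mathbf m .$$

Near $\bar x$, the equations $g=0$ define a smooth curve in $\Omega^d$, and $v_g$ is a nonvanishing tangent field on it. The irreducible component through $\bar x$ has degree at most $E^{d-1}$. The entries of $\mathbf m_k$ are the $k$-th derivatives of the monomials along $v_g$, evaluated at $\bar x$.

A linear functional killing $\mathbf m_0,\dots,\mathbf m_{\kappa-1}$ is therefore a polynomial of degree at most $N$ that vanishes to order at least $\kappa$ at $\bar x$ on this component. By Bézout's theorem it vanishes on the component, so it also kills $\mathbf m_\kappa$. Thus $\mathbf m_\kappa$ lies in the span of the earlier $\mathbf m_k$, and (13) follows.

**Step 3: an equation with invariant coefficients.**

Choose a basis of $H$ consisting of vectors $v_g(\bar x)$, and let $Y_1,\dots,Y_c$ be the corresponding derivations. In $\operatorname{gr}\mathcal D=\bigoplus_k\mathcal D_k/\mathcal D_{k-1}$, the field $\Omega$ is central. The classes of the $Y_i$ generate $\operatorname{gr}\mathcal D$ as an $\Omega$-algebra. Let $\mathfrak n$ be the Lie algebra over $\Omega$ generated by these classes.

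Let $\mathfrak g_k\subset\mathfrak g\cap\mathcal D_k$ be the span of the iterated brackets of at most $k$ of the $Y_i$. The degree $k$ part of $\mathfrak n$ is a quotient of $\mathfrak g_k/\mathfrak g_{k-1}$. By (11), $\dim\mathfrak n\le d-1$. Since $\mathfrak n$ is positively graded, it is nilpotent. It does not depend on $N$.

Filter $M=\mathcal D\mathbf m$ by the subspaces $\mathcal D_k\mathbf m$. The associated graded space is an $\mathfrak n$-module generated by the class of $\mathbf m$. By (13) and Lemma 7,
$$\dim M=O(N^{d-1}).$$
Fix $N$ so large that $\dim M<\binom{N+d}d$.

The space $M$ is stable under every $X_i$. Applying $X_i$ to a vector of its reduced row echelon basis gives a vector of $M$ with all pivot entries zero, and hence gives zero. So the entries of this basis lie in the field $\Omega_0=\bigcap_i\ker X_i$. Consequently some nonzero linear functional with coefficients in $\Omega_0$ kills $M$. Since $\mathbf m\in M$, this is a nonzero polynomial over $\Omega_0$ vanishing at $\bar x$.

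The field $\Omega_0$ is Galois-stable. Multiply the distinct conjugates of this polynomial, and then divide by a nonzero coefficient. We obtain a relation
$$\sum_{|\alpha|\le N'}c_\alpha\bar x^\alpha=0,\qquad c_\alpha\in\mathcal K\cap\Omega_0,$$
in which some $c_\alpha$ equals $1$. By (12), $\delta c_\alpha=0$ in $\mathcal S$.

**Step 4: return to the finite configurations.**

Write $c_\alpha=\bar A_\alpha/\bar B$, where $A_\alpha,B\in R$, $B\notin\mathfrak p$, and one $A_\alpha$ equals $B$. There are $U\in R\setminus\mathfrak p$ and $k\ge1$ such that
$$\sum_\alpha A_\alpha x^\alpha\in\mathfrak p,\qquad U\,(B\,\delta A_\alpha-A_\alpha\,\delta B)^k\in\mathfrak a\quad\text{for all }\alpha.\tag{14}$$
Write the memberships in $\mathfrak a$ as identities in its generators. Only finitely many $f\in\mathfrak p$ occur. Add $\sum A_\alpha x^\alpha$ to their list. By (10), there is a multiple $W\notin\mathfrak p$ of $BU$ with $Wf\in I$ for every listed $f$.

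For almost all $\iota$, these finitely many identities and vanishing statements hold in the $\iota$-th configuration, and $W$ does not vanish on all of $\Gamma_\iota$. The degrees of $W$, $B$ and the $A_\alpha$ are at most $C'D_\iota$, with $C'$ independent of $\iota$. Fix such an index $\iota>\max(N',EC')$ and drop it from the notation for the configuration.

Let $\gamma\in\Gamma$ be a curve on which $W$ is not identically zero. Every listed $f$ vanishes on $\gamma$. Some coordinate, say $x_1$, is nonconstant on $\gamma$. Let $g_i(x_1,x_{i+1})$ be the irreducible equation of the corresponding plane projection of $\gamma$. It involves $x_{i+1}$ and has degree at most $E<p$, so $\partial_{i+1}g_i$ does not vanish identically on $\gamma$.

For this tuple $g$, the field $v_g$ is tangent to $\gamma$ and generically nonzero on it. So $\delta$ induces a nonzero derivation of the function field of $\gamma$, and every $\delta^lf$ with $f$ listed vanishes on $\gamma$. The identities behind (14) give $\delta(A_\alpha/B)=0$ on $\gamma$.

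If $A_\alpha/B$ were nonconstant on $\gamma$, it would have degree at most $EC'D<p$. It would then be separating, and could not be killed by a nonzero derivation. So it is constant. Therefore
$$\Phi_\gamma(x)=\sum_\alpha(A_\alpha/B)|_\gamma\;x^\alpha$$
is a nonzero polynomial over $F$, of degree at most $N'$, that vanishes on $\gamma$.

If two curves $\gamma,\gamma'\in\Gamma$ meet at a point where $W\ne0$, evaluating the $A_\alpha/B$ there shows that $\Phi_\gamma=\Phi_{\gamma'}$. Fix a curve $\gamma_0$ with $W|_{\gamma_0}\not\equiv0$, and let
$$\Gamma'=\{\gamma\in\Gamma:W|_\gamma\not\equiv0,\ \Phi_\gamma=\Phi_{\gamma_0}\}.$$
This set lies in a hypersurface of degree at most $N'$. Each of its curves meets the curves of $\Gamma\setminus\Gamma'$ only at zeros of $W$, and so in at most $EC'D$ points. This contradicts the choice of the $\iota$-th counterexample. ∎

## 4. Proofs of the theorems

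We use the following standard facts about projection. Let $d\ge3$, and let $\Sigma\subset F^d$ be a hypersurface containing finitely many given points and irreducible curves. A generic linear projection $\pi:F^d\to F^{d-1}$ is finite on $\Sigma$. It keeps the points distinct, keeps the curves distinct, and does not increase their degrees. If $V\subset F^{d-1}$ is a $j$-dimensional variety, then $\Sigma\cap\pi^{-1}(V)$ is a $j$-dimensional variety of degree at most $\deg\Sigma\cdot\deg V$.

### Proof of Theorem 1

We induct on $d$. Discard lines so that $n=\lceil rm/s\rceil\le2rm/s$. Apply Proposition A(i) with $\varepsilon=1/(2C_B)$, where $C_B=C_B(d,1)$. If $n\gtrsim r^2s^{d-1}$, then also $m\gtrsim rs^d$, and the variety $F^d$ works.

Otherwise at least $n/2$ lines lie in a hypersurface of degree at most $s/(2C_B)$. Apply Proposition B repeatedly to partition these lines into sets $L_1,L_2,\dots$. Each $L_i$ lies in a hypersurface of degree at most $C_B$, and each of its lines meets the lines of the later sets in at most $s/2$ points.

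Let $P_i$ consist of the points of $P$ that lie on a line of $L_i$ and on no line of a later set. The $P_i$ are disjoint. Every line of $L_i$ contains at least $s'=\lceil s/2\rceil$ points of $P_i$. For some $i$ we have $|L_i|/|P_i|\ge n/(2m)$, and hence
$$|L_i|\,s'\ge(r/4)|P_i|.$$

If $d=2$, then $|L_i|\le C_B$ and $|P_i|\ge s'$. This gives $r\le4C_B$, which is false for large $C$. If $d\ge3$, project $(P_i,L_i)$ to $F^{d-1}$ and apply the induction hypothesis with parameters $r/4$ and $s'$. Then pull the resulting variety back to the hypersurface containing $L_i$. ∎

### Proof of Theorem 3

We first prove the following claim, for a suitable $C_0=C_0(d,E)$.

*Suppose $C_0\le s\le p$, and every curve of a nonempty family contains at least $s$ two-rich points of that family. Then, for some $2\le j\le d$, a $j$-dimensional variety of degree at most $C_0$ contains at least $s^{j-1}/C_0$ of the curves.*

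Put $D=\lfloor s/(2C_B)\rfloor$. Vanishing on a curve imposes at most $ED+1$ linear conditions on polynomials of degree at most $D$. So either the family has $\gtrsim s^{d-1}$ members, and $F^d$ works, or it lies in a hypersurface of degree at most $D$.

In the latter case, Proposition B gives a nonempty subfamily in a hypersurface of degree at most $C_B$. Each of its curves contains at least $s/2$ two-rich points of the subfamily. For $d=2$ this contradicts Bézout's theorem when $C_0$ is large. For $d\ge3$, we project, induct on $d$, and pull back. This proves the claim.

Now take $\Delta\ge C_0$, $C=2C_0$ and $s=CQ$. Since $s^{j-1}/C_0>q_j$ for every $j$, every nonempty subfamily of $\Gamma$ has a curve that meets the others in fewer than $s$ points. Removing such curves one at a time gives the required order. ∎

### Proof of Theorem 2

Let $C$ and $\Delta$ exceed the constants of Theorems 1 and 3 for lines, and let $c$ be small. With $Q$ as in Theorem 3, the hypotheses give $Q\le\sqrt c\,p$. The order in Theorem 3 then shows that
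$$I(P,L')\le m+CQ|L'|\qquad\text{for every }L'\subset L.$$
So the lines with more than $2CQ$ points of $P$ contribute at most $2m$ incidences.

For an integer $s$ with $C\le s\le2CQ$, let $n_s$ be the number of lines with at least $s$ points of $P$. We claim that
$$r:=\frac{n_ss}m\lesssim\max_j\Big(\frac{q_j}{s^{j-1}}\Big)^{1/2}.\tag{15}$$
The right side is $\gtrsim1$ because $s\le2CQ$, so we may assume $r\ge C$. For small $c$, the number $r'=\min(r,p/s)$ is also at least $C$. Theorem 1 gives $q_j\ge r'^2s^{j-1}/C$ for some $j$. If $r'=p/s$, this yields $q_2\ge p/C$ when $j=2$, and $n\ge p^2/C$ when $j\ge3$. Both are excluded, so $r'=r$ and (15) holds.

Let $s_0\ge C$ be an integer. Summing (15) over the values $s=2^is_0\le2CQ$ gives
$$I(P,L)\lesssim m+ns_0+\sum_jmq_j^{1/2}s_0^{-(j-1)/2}.$$
Take
$$s_0=\Big\lceil C+\max_j\big(mq_j^{1/2}/n\big)^{2/(j+1)}\Big\rceil .$$
The last sum is then $O(ns_0)$, and (1) follows.

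For $r$ above a large constant, (2) follows by applying (1) to the set of $r$-rich points, for which $I(P,L)\ge rm$. For bounded $r\ge2$, it follows from Theorem 3. ∎

### Proof of Theorem 4

Pairs of points of $P$ determine every direction, so $|P|^2\ge p^{d-1}$. We may therefore assume that $s$ is an integer, $s\ge8$, and $k:=\lfloor p/(1000d^2)\rfloor\ge8$.

Let $J=\{1,\dots,k\}$. For each $b\in J^{d-1}$, choose a line of direction $(1,b)$ containing $s$ points of $P$. This gives $n=k^{d-1}$ lines. Apply Proposition A(ii) over $\overline{\mathbb F}_p$ with
$$s'=\min(s,k)\gtrsim s,\qquad r=ns'/|P|,\qquad \varepsilon=1/4.$$

If a nonzero polynomial of degree at most $k/4$ vanishes on a line of direction $(1,b)$, its top homogeneous part vanishes at $(1,b)$. By the Schwartz–Zippel lemma, this happens for at most $n/4$ of our lines. So the second alternative of Proposition A is impossible, and $n\gtrsim r^2s'^{\,d-1}$. Equivalently,
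$$|P|^2\gtrsim n\,s'^{\,d+1}\gtrsim p^{d-1}s^{d+1}.\qquad∎$$
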